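\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{que}[theorem]{Question}

\renewcommand{\phi}{\varphi}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Net}{\mathrm{Net}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{Conjugacy of minimal subshifts over countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that conjugacy of free minimal subshifts of $2^G$ is a universal countable Borel equivalence relation when $G$ is non-amenable, and also when $G$ is a finitely generated solvable group of exponential growth. This solves a problem of Gao, Jackson and Seward for these groups. We also show that the relation is not hyperfinite whenever $G$ is neither locally finite nor virtually cyclic. For $G=\Z^2$ this holds already for Toeplitz subshifts, which answers a question of Sabok and Tsankov about amenable groups.
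\end{abstract}

Fix a countably infinite group $G$ and a finite set $A$, and let $G$ act on $A^G$ by $(g\cdot x)(v)=x(vg)$. A non-empty closed invariant set $X\subseteq A^G$ is a \emph{subshift}. It is \emph{minimal} if it contains no smaller subshift, and \emph{free} if all of its points have trivial stabilizer. Two subshifts are \emph{conjugate} if there is an equivariant homeomorphism between them. We write $\cong_G$ for conjugacy on the standard Borel space of free minimal subshifts of $2^G$.

Conjugacies are given by block codes, so $\cong_G$ is a countable Borel equivalence relation. Such relations are compared by Borel reducibility (see \cite{JKL}). Near the bottom lie the \emph{hyperfinite} relations, which belong to the larger class of \emph{treeable} relations. At the top lie the \emph{universal} ones, to which all others reduce. If minimality is dropped, conjugacy is universal for $G=\Z$ by a theorem of Clemens \cite{Cl}, and for every $G$ that is not locally finite by a theorem of Gao, Jackson and Seward \cite{GJS}. The latter authors also prove that $\cong_G$ is never smooth, and that it is hyperfinite for locally finite $G$. Their Problem 9.4.11 asks for the complexity of $\cong_G$ in general.

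Most later work concerns Toeplitz subshifts. A function on a residually finite group is \emph{Toeplitz} if it is locally constant for the profinite topology. The orbit closure of a Toeplitz point of $A^G$ is minimal and is called a \emph{Toeplitz subshift}. Sabok and Tsankov \cite{ST} show that conjugacy of free Toeplitz subshifts is not hyperfinite when $G$ is residually finite and non-amenable. In their Question 1.3 they ask whether conjugacy of Toeplitz subshifts is hyperfinite for $\Z$, and whether it is hyperfinite for every residually finite amenable group. Over $\Z$, amenability or hyperfiniteness is known for several subclasses \cite{ST,Ka,GLPS}. Over $\Z^2$, non-smoothness appears in \cite{KTD}. For Cantor minimal systems that need not be subshifts, see the recent paper \cite{DDSWY}. We know of no group for which $\cong_G$ is shown in the literature to be universal, and of no amenable group for which it is shown not to be hyperfinite.

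We prove three theorems. The first determines the complexity of $\cong_G$ for a large class of groups.

\begin{theorem}\label{Thm:Universal}
Let $G$ be a countable group which is non-amenable, or which has a finitely generated virtually solvable quotient of exponential growth. Then $\cong_G$ is a universal countable Borel equivalence relation.
\end{theorem}

This includes amenable groups such as the lamplighter group and $\mathrm{BS}(1,2)$. By the Tits alternative \cite{Ti}, it includes every finitely generated linear group of exponential growth.

\begin{theorem}\label{Thm:NotTreeable}
Let $G$ be a countable group which is neither locally finite nor virtually cyclic. Then $\cong_G$ is not treeable, and in particular not hyperfinite.
\end{theorem}

\begin{theorem}\label{Thm:Toeplitz}
Let $G$ be a countable residually finite group with a finitely generated subgroup that is not virtually cyclic. Then conjugacy of free Toeplitz subshifts of $2^G$ is not treeable.
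\end{theorem}

Thus, among groups that are not virtually cyclic, $\cong_G$ is hyperfinite exactly when $G$ is locally finite. Theorem~\ref{Thm:Toeplitz} answers the second question of Sabok and Tsankov in the negative. We do not decide their first question, which concerns $\Z$.

The starting point is Zucker's construction \cite{Zu} of minimal flows with large centralizer. He lays out copies of $H$-flows along a blueprint of $G$, and prints patterns into strongly irreducible subshifts, in order to make a subflow of $2^{G\times H}$ minimal for $G$ without breaking the symmetry under $H$. Here we let $H$ move the minimal flow rather than preserve it, so that orbits of $H$ land inside conjugacy classes. The obstacle is that a subflow of $(2^H)^G$ has an infinite alphabet. We overcome it with blueprints whose levels are linked by steps of bounded length. These let us store the $H$-direction inside $G$, with $H$ acting by block codes.

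Three preliminary sections come first. They treat sparse subshifts, the two kinds of blueprint that we need, and strongly irreducible subshifts. The theorems are proved in the last section.

\section{Sparse subshifts}

A \emph{flow} is a non-empty compact metrizable space with a continuous action. For a subshift $X$ and a finite $F\subseteq G$, put $P_F(X)=\{x|_F:x\in X\}$. Sets $S,T\subseteq G$ are \emph{$D$-apart} if $DS\cap DT=\emptyset$, and a set is \emph{$D$-spaced} if its points are pairwise $D$-apart. A set is \emph{$F$-syndetic} if it meets $Fg$ for every $g\in G$, and \emph{syndetic} if this holds for some finite $F$. A maximal $D$-spaced set is $D^{-1}D$-syndetic. By a \emph{window} we mean a finite symmetric subset of $G$ containing $1_G$.

Our first lemma combines two known uses of the Lov\'asz local lemma, due to Aubrun, Barbieri and Thomass\'e \cite{ABT} and to Bernshteyn \cite{Be}.

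\begin{lemma}\label{Lem:LLL}
Let $D\subseteq G$ be finite with $1_G\in D$. There are a $D$-spaced set $S\subseteq G$ and finite $D$-spaced sets $C_h$, for $h\neq 1_G$, such that for every $h\ne 1_G$ and $g\in G$, some $c\in C_h$ satisfies $cg\in S$ and $chg\notin S$. In particular, the orbit closure of the indicator function $1_S$ is free.
\end{lemma}

\begin{proof}
List $G\setminus\{1_G\}$ as $h_1,h_2,\dots$. Put $k=|D|^2+1$ and $\delta=2^{-k-1}$, and let $M$ be a large integer. As $G$ is infinite, we can choose $C_{h_n}$ of size $Mn$ so that the sets $D^{-1}Dc\cup\{ch_n\}$, for $c\in C_{h_n}$, are pairwise disjoint.

Choose $\eta\in 2^G$ uniformly at random. Let $\mathcal{E}_{n,g}$ be the event that there is no $c\in C_{h_n}$ for which $cg$ is the unique point of $D^{-1}Dcg\cup\{ch_ng\}$ where $\eta$ equals $1$. It has probability at most $(1-2^{-k})^{Mn}\le e^{-2\delta Mn}$. It depends on at most $kMn$ coordinates, and for each $m$ it shares a coordinate with at most $k^2M^2nm$ events $\mathcal{E}_{m,g'}$. Put $p_n=e^{-\delta Mn}$. If $M$ is large, then for all $n$,
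\[
p_n\prod_{m\ge1}(1-p_m)^{k^2M^2nm}\ \ge\ p_n\exp\Big(-2k^2M^2n\sum_{m\ge 1}me^{-\delta Mm}\Big)\ \ge\ e^{-2\delta Mn}.
\]
By the general local lemma \cite[Lemma 5.1.1]{AlS} and compactness, some $\eta$ avoids all of these events. Let $S$ be the set of $v$ such that $v$ is the unique point of $D^{-1}Dv$ where $\eta$ equals $1$. This set is as required. Every $y$ in the orbit closure of $1_S$ differs from $h\cdot y$ somewhere on $C_h$, which gives freeness.
\end{proof}

For a countable discrete set $L$, let $L^+=L\cup\{*\}$ be its one-point compactification. We view partial maps from $G$ to $L$ as points of $(L^+)^G$. Given a window $E$ and a non-empty finite set $A$, let $\Sp(E,A)$ be the subshift of partial maps from $G$ to $A$ with $E^4$-spaced domain. Let $\Sp(E)\subseteq 2^G$ be the subshift of $E^4$-spaced sets, and let $\Net(E)\subseteq 2^G$ be the subshift of maximal $E^2$-spaced sets. The next lemma returns us to the alphabet $2$.

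\begin{lemma}\label{Lem:Binary}
If $4|A||E|^8\le 2^{|E|/2}$, then $\Sp(E,A)\times\Sp(E)\times\Net(E)$ is conjugate to a subshift of $2^G$.
\end{lemma}

\begin{proof}
Put $n=|E|$. Suppose $P\subseteq E$ is non-empty and $Pg=P$ with $g\ne1_G$. Then $g\in E^2$, and $P$ is a union of cosets of $\langle g\rangle$ contained in $E$. So there are at most $n^22^{n/2}$ such sets $P$. Moreover, a non-empty subset of $E$ has at most $n$ right translates inside $E$. Hence there is a family $\mathcal{P}$ of non-empty subsets of $E$ with
\[
|\mathcal{P}|\ge (2^n-1-n^22^{n/2})/n\ge 2^{n/2}
\]
such that the map $(P,v)\mapsto Pv$ is injective on $\mathcal{P}\times G$.

An $E^4$-spaced set meets $E^4$ at most once. So $X=\Sp(E,A)\times\Sp(E)$ has at most $(1+|A|n^4)(1+n^4)\le 2^{n/2}$ patterns on $E^4$. Fix an injection $\iota\colon P_{E^4}(X)\to\mathcal{P}$, and send $(x,\Lambda)\in X\times\Net(E)$ to the set
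\[
\bigcup_{v\in\Lambda}\iota\big((v\cdot x)|_{E^4}\big)\,v .
\]
This map is continuous and equivariant. Since $\Lambda$ is $E^2$-spaced, two points $u,u'$ of the union belong to the same term exactly when $u'u^{-1}\in E^2$. So the union determines its terms, and these determine $\Lambda$ and the restriction of $x$ to $E^4\Lambda=G$.
\end{proof}

Minimality will come from the following standard observation.

\begin{lemma}\label{Lem:Coding}
Let $f$ be an equivariant map from a minimal flow $\Omega$ to a flow, and let $\Omega_0$ be a non-empty invariant set of points at which $f$ is continuous. Then $\overline{f(\Omega_0)}$ is minimal.
\end{lemma}

\begin{proof}
Fix $z\in\Omega_0$. The preimage of any neighborhood $V$ of $f(z)$ has interior, so $\{g:g\cdot f(z)\in V\}$ is syndetic. Thus the orbit closure of $f(z)$ is minimal. It contains $f(z')$ for each $z'\in\Omega_0$, since $G\cdot z$ is dense and $f$ is continuous at $z'$.
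\end{proof}

Suppose $R$ is a subshift and $Z\subseteq (L^+)^G\times R$ is a minimal flow. Call $z\in Z$ \emph{regular} if for each $v\in G$, the function $(\lambda,r)\mapsto\lambda(v)$ is constant on a neighborhood of $z$ in $Z$. For a given $v$, this fails only on the boundary of the closed set where $\lambda(v)=*$. So the regular points form a comeager invariant set.

\section{Blueprints}

A blueprint in the sense of \cite{GJS,Zu} is a hierarchy of syndetic sets. We need hierarchies in which one passes between levels by steps from a single finite set. In a \emph{ladder} the steps lead down a line of levels. In a \emph{folding} they lead through a tree of levels.

\begin{defin}\label{Def:Ladder}
Let $E$ be a window. An \emph{$E$-ladder} is a partial map $\psi$ from $G$ to $\omega$, with $E^4$-spaced domain, such that:
\begin{itemize}
\item[(L1)] each set $\psi^{-1}(i)$ is syndetic;
\item[(L2)] if $\psi(v)=i+1$, then $\psi(bv)=i$ for some $b\in E^9$.
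\end{itemize}
\end{defin}

Join $v$ to $ev$ for $e\in E$ to make $G$ into a graph. An \emph{$E$-ray} is a sequence $\Gamma=(\gamma_i)_{i<\omega}$ of pairwise $E^4$-apart points with $\gamma_0=1_G$ and $\gamma_{i+1}\in E^9\gamma_i$. Every infinite injective path starting at $1_G$ contains an $E$-ray: let $\gamma_{i+1}$ be the point following the last visit of the path to $E^8\gamma_i$. We write $\Gamma_n=\{\gamma_0,\dots,\gamma_n\}$.

\begin{lemma}\label{Lem:Small}
Suppose $G$ is neither locally finite nor virtually cyclic. Then there are arbitrarily large windows $E$ admitting an $E$-ray $\Gamma$ with the following property. For each finite $F\subseteq G$ there is a finite $F'\subseteq G$ such that $F'g\not\subseteq F\Gamma$ for all $g\in G$.
\end{lemma}

\begin{proof}
Take any window $E$ generating an infinite subgroup $K$, with $K=G$ if $G$ is finitely generated. Choose $\Gamma$ inside a geodesic ray of $K$.

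If $G$ is not finitely generated, there is $g_0\notin FK$. Put $F'=\{1_G\}\cup g_0F^{-1}$. If $F'g\subseteq FK$, then $g=fk$ with $f\in F$ and $k\in K$, and so $g_0k=g_0f^{-1}g\in FK$. This is a contradiction.

If $K=G$, choose $c$ with $F\subseteq E^c$. The ball $E^{m+c}g$ contains at most $2m+2c+1$ points of $\Gamma$. So $E^mg\subseteq F\Gamma$ implies $|E^m|\le|F|(2m+2c+1)$. This inequality fails for some $m$, because groups of linear growth are virtually cyclic \cite{Ju}. Put $F'=E^m$.
\end{proof}

The reverse induction in the next proof is modeled on the construction of blueprints in \cite{Zu}.

\begin{prop}\label{Prop:Ladder}
If $G$ is neither locally finite nor virtually cyclic, then $G$ has $E$-ladders for arbitrarily large windows $E$.
\end{prop}

\begin{proof}
Take $E$ and $\Gamma$ from Lemma~\ref{Lem:Small}, and put $C_0=E^4$. Given $C_n$, put $J_n=(C_n\Gamma_n)^{-1}C_n$, let $F_n$ be the set that the lemma assigns to $J_n$, and put $C_{n+1}=C_n\cup F_n^{-1}J_n$. Observe that $\Gamma_nt$ is $C_n$-apart from a set $\sigma$ exactly when $t\notin J_n\sigma$.

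Fix $N$. We define sets $T_N,\dots,T_0$ in this order, and call $\Gamma_nt$, for $t\in T_n$, a \emph{segment of level $n$}. Say that $t$ is \emph{$n$-admissible} if $t\notin J_n\sigma$ for every segment $\sigma$ of level greater than $n$. Let $T_n$ be a maximal $C_n\Gamma_n$-spaced set of $n$-admissible points. The segments of levels at least $n$ are then pairwise $C_n$-apart.

Let $g\in G$. If $J_n\sigma$ meets $F_ng$, then $g\in C_{n+1}\sigma$. This happens for at most one segment $\sigma$ of level greater than $n$. That segment lies in a right translate of $\Gamma$, so $J_n\sigma$ does not cover $F_ng$. Hence $F_ng$ contains an $n$-admissible point $t$. By maximality, $T_n$ meets $J_n\Gamma_nt$. So $T_n$ is $J_n\Gamma_nF_n$-syndetic, and this bound does not depend on $N$.

Letting $N\to\infty$ along a subsequence, we obtain syndetic sets $T_n$, for all $n<\omega$, whose segments are pairwise $E^4$-apart. Put $\psi(\gamma_it)=i$ for $t\in T_n$ and $i\le n$.
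\end{proof}

Theorem~\ref{Thm:Toeplitz} needs a Toeplitz version. The set $T$ below will provide freeness.

\begin{prop}\label{Prop:ToeplitzLadder}
Let $G$ be as in Theorem~\ref{Thm:Toeplitz}. For arbitrarily large windows $E$, there are an $E$-ladder $\psi$ and a set $T\subseteq\dom(\psi)$ such that $\psi\colon G\to\omega\cup\{*\}$ and $1_T$ are Toeplitz, and each $T\cap\psi^{-1}(n)$ is a coset of a finite index normal subgroup $N_n$, with $\bigcap_nN_n=\{1_G\}$.
\end{prop}

\begin{proof}
Fix decreasing finite index normal subgroups $G_k$ with trivial intersection, and view $G$ as a dense subgroup of $\widehat G=\varprojlim G/G_k$. Closures are taken in $\widehat G$. Let $K\le G$ be finitely generated and not virtually cyclic, and let $E$ be a large window generating $K$. We first find an infinite injective path from $1_G$ with nowhere dense closure.

Suppose $K$ has infinitely many ends. By Stallings' theorem it has a non-abelian free subgroup, and we may assume that $E$ contains an element $g$ of infinite order. The closed subgroup $\overline{\langle g\rangle}$ is not open, since $G$ is not virtually abelian. So it is nowhere dense, and the path $(g^i)_{i<\omega}$ works.

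Otherwise $K$ has one end. Put $K_k=K\cap G_k$. Call $P\subseteq K$ \emph{good} if it is non-empty and connected, and $PK_k=P$ for some $k$. We claim that for each good $P$ and each non-empty open $U\subseteq\widehat G$, there is a good $P'\subseteq P$ with $U\not\subseteq\overline{P'}$. We may assume that there is $v\in P\cap U$. The graph $P$ is quasi-isometric to $K$, so $P\setminus\{v\}$ has a unique infinite component. Let $F$ be the finite complement of this component in $P$. Choose a finite connected set $F'\subseteq P\setminus F$ containing all neighbors of $F$ in $P\setminus F$. Take $m\ge k$ so large that the sets $(F\cup F')a$, for $a\in K_m$, are pairwise disjoint. Then $P'=P\setminus FK_m$ is good, since any passage of a path through $Fa$ can be rerouted through $F'a$. Also $P'$ misses $vG_m$, so $v\notin\overline{P'}$. This proves the claim.

Starting from $K$ and running through a countable base, we obtain decreasing good sets $P_j$ such that $C=\bigcap_j\overline{P_j}$ is nowhere dense. Each $P_j$ contains an infinite injective path $(g^j_iv_j)_{i<\omega}$ with $g^j_0=1_G$. Along a subsequence, $v_j$ converges to some $z\in\widehat G$ and each $g_i^j$ is eventually equal to some $g_i$. The injective path $(g_i)_{i<\omega}$ lies in $Cz^{-1}$.

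In both cases we get an $E$-ray $\Gamma$ with $\overline\Gamma$ nowhere dense. We now choose cosets $U_n$ of $\overline{G_{k_n}}$, with $k_n\ge n$ and $G_{k_n}\cap E^8=\{1_G\}$, so that the clopen sets $E^4\gamma_iU_n$, for $i\le n<\omega$, are pairwise disjoint and miss $E^4\overline\Gamma$. At stage $n$, the set $E^4\Gamma_nz$ misses all the earlier sets whenever $z$ is close to $1_G$. It misses $E^4\overline\Gamma$ for a dense open set of $z$. Pick $z$ with both properties, and let $U_n$ be a small enough coset containing $z$.

By the Baire category theorem, there is $z_0\in\widehat G$ whose $G$-orbit avoids the boundary of the open set $\bigcup_{i\le n<\omega}\gamma_iU_n$. Put $\psi(v)=i$ if $vz_0\in\gamma_iU_n$ for some $n\ge i$. Let $T$ be the set of $v$ with $vz_0\in\gamma_nU_n$ for some $n$. These are as required, with $N_n=G_{k_n}$.
\end{proof}

We turn to foldings. From now on $H$ is the free group of rank two, and $\Sigma$ is the set consisting of its two generators and their inverses.

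\begin{defin}\label{Def:Folding}
Let $\pi\colon G\to Q$ be a homomorphism onto an infinite group, let $E$ be a window, and let $B\subseteq G$ be finite. An \emph{$(E,B)$-folding} over $\pi$ is a partial map $\phi$ from $G$ to $Q\times H$, with $E^4$-spaced domain, such that:
\begin{itemize}
\item[(F1)] the set $\{v:\phi(v)=(\pi(v),1_H)\}$ is syndetic;
\item[(F2)] if $\phi(v)=(q,h)$ and $s\in\Sigma$, then $\phi(bv)=(q,hs)$ for some $b\in B$.
\end{itemize}
We call $G$ \emph{foldable} if it has such a folding with $16|B|^4|E|^8\le 2^{|E|/2}$.
\end{defin}

For non-amenable groups we use a paradoxical decomposition. The idea of storing infinitely many bits per site in this way goes back at least to Seward \cite{Se}, in the measurable setting.

\begin{prop}\label{Prop:NonAmenable}
Every non-amenable countable group is foldable.
\end{prop}

\begin{proof}
We take $Q=G$ and $\pi$ the identity. By F\o lner's criterion there is a window $S$ with $|SF|\ge2|F|$ for all finite $F\subseteq G$. Fix $c$ with $2^c\ge5|S|^8$. Put $E=S^m$ and $B=E^{c+8}$. Since $|B|\le|E|^{c+8}$, the inequality in Definition~\ref{Def:Folding} holds for large $m$.

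Let $\Lambda$ be a maximal $E^4$-spaced set. For finite $F\subseteq\Lambda$ we have $E^cF\subseteq E^8(\Lambda\cap BF)$, and therefore
\[
|\Lambda\cap BF|\ge 2^{cm}|F|/|S|^{8m}\ge5|F|.
\]
By Hall's theorem there are five injections $p_i\colon\Lambda\to\Lambda$, for $i\in\{0\}\cup\Sigma$, with disjoint images and with $p_i(v)\in Bv$. The points $p_{s_\ell}\cdots p_{s_1}(v)$, where $v\in p_0(\Lambda)$ and $s_1\cdots s_\ell$ is a possibly empty word over $\Sigma$, are pairwise distinct. Put $\phi(p_{s_\ell}\cdots p_{s_1}(v))=(v,s_1\cdots s_\ell)$. Then (F2) is clear, and (F1) holds because $p_0(\Lambda)$ is syndetic.
\end{proof}

In an amenable group there is no room for a separate tree at each point of a syndetic set. We therefore let trees merge inside the cosets of $\ker\pi$. The merging comes from a contraction of a local field.

\begin{fact}\label{Fact:Groves}
If a finitely generated virtually solvable group is not virtually nilpotent, then some finite index subgroup has a homomorphism to the affine group of a field whose image is not virtually nilpotent (Groves \cite{Gr}; see also \cite{Br}). If $\kappa$ is an element of infinite multiplicative order in a finitely generated field, then the field embeds in a local field in which $|\kappa|\ne1$ \cite[Lemma 4.1]{Ti}.
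\end{fact}

\begin{prop}\label{Prop:Solvable}
If $G$ has a finitely generated virtually solvable quotient of exponential growth, then $G$ is foldable.
\end{prop}

\begin{proof}
A finitely generated group of affine maps whose multipliers are roots of unity is virtually abelian. So Fact~\ref{Fact:Groves} gives a finite index subgroup $G_0\le G$, which we may take to be normal, a local field $\mathbb K$, and a homomorphism $\rho\colon G_0\to\mathrm{Aff}(\mathbb K)$ whose image is non-abelian and contains a contraction $\rho(g)$. After moving the origin, $\rho(g)$ is multiplication by some $\kappa$ with $|\kappa|<1$.

Put $N=[G_0,G_0]$. This group is normal in $G$, and $Q=G/N$ is infinite. Let $\pi$ be the quotient map. For $a\in N$, the map $\rho(a)$ is translation by some $\tau(a)$. The additive group $\tau(N)$ is non-zero and satisfies $\kappa\tau(N)=\tau(N)$. Let $V$ be its closure, and let $V_r$ be the compact ball of radius $r$ about $0$ in $V$. Choose representatives $t$ for the right cosets of $\langle N,g\rangle$ in $G$, and put $\xi(ut)=\rho(u)(0)$ for $u\in\langle N,g\rangle$. The map $\xi\colon G\to V$ satisfies
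\[
\xi(av)=\xi(v)+\tau(a)\quad(a\in N),\qquad \xi(gv)=\kappa\xi(v).
\]

Pick five distinct points $c_i\in\tau(N)\cap V_{1/2}$, for $i\in\{0\}\cup\Sigma$. Replacing $g$ and $\kappa$ by a power, we may assume that the maps $f_i(\eta)=\kappa\eta+c_i$ send $V_1$ into itself with disjoint images. For a word $w=s_1\cdots s_\ell$ over $\Sigma$, put $O_w=f_{s_\ell}\cdots f_{s_1}f_0(V_1)$. These sets are pairwise disjoint, and $O_\emptyset$ has interior in $V$.

Next we build a grid. Choose a finite $\Delta\subseteq\tau(N)$ with $0\in\Delta$ and $\kappa^{-1}V_4\subseteq\Delta+V_1$. Put $\Lambda_0=\{0\}$. Let $\Lambda_{i+1}$ be a maximal subset of $\kappa^{-1}\Lambda_i+\Delta$ that contains $\Lambda_i$ and has all distances at least $3$. This is possible since $\Lambda_i\subseteq\kappa^{-1}\Lambda_i+\Delta$ by induction. By maximality, $\Lambda_{i+1}+V_4\supseteq\kappa^{-1}(\Lambda_i+V_4)$. So $\Lambda=\bigcup_i\Lambda_i$ has all distances at least $3$, and
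\[
\Lambda+V_4=V,\qquad \kappa\Lambda\subseteq\Lambda+\kappa\Delta .
\]

Let $E\subseteq N$ be a large window. Choose $j\ge0$ such that $2|\kappa|^j<|\tau(e)|<|\kappa|^{-j}$ for every $e\in E^8$ with $\tau(e)\ne0$. For each word $w=s_1\cdots s_\ell$, put
\[
\phi_0(v)=(\pi(g^{-\ell}v),\,s_1\cdots s_\ell)\quad\text{if}\quad\xi(v)\in\kappa^{-j}\Lambda+\kappa^jO_w .
\]
The sets on the right are disjoint for distinct words, so $\phi_0$ is a well defined partial map. The compact set $\kappa^{-j}V_4$ is covered by finitely many $\tau(N)$-translates of $\kappa^jO_\emptyset$, so $\phi_0$ satisfies (F1).

For (F2), suppose $\xi(v)=\kappa^{-j}p+\kappa^j\eta$ with $p\in\Lambda$ and $\eta\in O_w$, and let $s\in\Sigma$. Write $\kappa p=p'+\kappa\delta$ with $p'\in\Lambda$ and $\delta\in\Delta$. Take $a\in N$, depending only on $s$ and $\delta$, with $\tau(a)=\kappa^jc_s-\kappa^{1-j}\delta$. Then
\[
\xi(agv)=\kappa^{-j}p'+\kappa^jf_s(\eta),\qquad \pi(g^{-\ell-1}agv)=\pi(g^{-\ell}v).
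\]
So $\phi_0$ satisfies (F2) with a set $B_0$ of size at most $4|\Delta|$.

It remains to thin out the domain. If $v$ and $ev$ lie in $\dom(\phi_0)$ and $e\in E^8$, the choice of $j$ forces $\tau(e)=0$. Hence $\phi_0(ev)=\phi_0(v)$, and also $\pi(ev)=\pi(v)$. It follows that the restriction of $\phi_0$ to a maximal $E^4$-spaced subset of its domain is an $(E,B)$-folding with $B=E^8B_0$. We have $|B|\le4|\Delta||E|^8$, and $\Delta$ does not depend on $E$. As $N$ is infinite, we can take $E$ large enough for the inequality in Definition~\ref{Def:Folding}.
\end{proof}

\section{Strongly irreducible subshifts}

Throughout this section $\pi\colon G\to Q$ is a homomorphism onto an infinite group. Subshifts are over $Q$, and we also regard them as $G$-flows through $\pi$. Glasner, Tsankov, Weiss and Zucker \cite{GTWZ} prove that $Q$ has continuum many mutually disjoint minimal flows. We need a continuously indexed family of binary subshifts which is moreover disjoint from a given minimal $G$-flow, so we include a proof.

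\begin{defin}
A subshift $X$ is \emph{$D$-irreducible}, for a finite $D\ni 1_Q$, if whenever $S_0,S_1\subseteq Q$ are $D$-apart and $x_0,x_1\in X$, a single point of $X$ agrees with $x_0$ on $S_0$ and with $x_1$ on $S_1$. It is \emph{strongly irreducible} if this holds for some $D$.
\end{defin}

By induction and compactness, the same then holds for any family of pairwise $D$-apart sets. Finite products of strongly irreducible subshifts are strongly irreducible. We say that a point $x$ \emph{shows} a pattern $\alpha$ with domain $E$ if $(q\cdot x)|_E=\alpha$ for some $q\in Q$. The case $n=1$ of the next lemma is the printing argument of \cite{FTVF}, variants of which are used in \cite{Zu,FSZ}.

\begin{lemma}\label{Lem:Print}
Let $X_1,\dots,X_n$ be strongly irreducible, and let $E\subseteq Q$ be finite. There are strongly irreducible $X_i'\subseteq X_i$ such that every point of $\prod_iX_i'$ shows every pattern in $P_E(\prod_iX_i)$.
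\end{lemma}

\begin{proof}
We may assume $1_Q\in E$. First let $n=1$, and let $X=X_1$ be $D$-irreducible. Choose a finite $U\ni1_Q$ and a pattern $\alpha\in P_U(X)$ containing a translate of each member of $P_E(X)$. Put $C=DU$. Let $X'$ be the set of $x\in X$ for which there is a maximal $C$-spaced set $T$ with $(t\cdot x)|_U=\alpha$ for all $t\in T$. This set is closed and invariant, and it is non-empty by irreducibility.

We check that $X'$ is $D'$-irreducible for $D'=(CC^{-1})^2D$. Let $S_0,S_1$ be $D'$-apart, and let $x_0,x_1\in X'$ have witnesses $T_0,T_1$. Put $T_i'=T_i\cap C^{-1}CC^{-1}DS_i$. Then $T_0'\cup T_1'$ is $C$-spaced. Extend it to a maximal $C$-spaced set $T$, and let $t$ be one of the new points. If $Ct$ met $DS_i$, then any $t'\in T_i$ with $Ct'\cap Ct\neq\emptyset$ would lie in $T_i'$. Such a $t'$ exists by maximality of $T_i$, which contradicts the spacing of $T$. So the sets $S_0\cup UT_0'$, $S_1\cup UT_1'$, and $Ut$ for new $t$, are pairwise $D$-apart. Some point of $X$ agrees with $x_0$ on the first, agrees with $x_1$ on the second, and carries $\alpha$ on each of the others. This point lies in $X'$.

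Now let $n>1$, and put $Y=\prod_{i<n}X_i$. Choose $D$ such that $Y$ and $X_n$ are $D$-irreducible. By Lemma~\ref{Lem:LLL} applied to $Q$, there are $DE$-spaced sets $C$ and $S$ such that $C$ is finite and $S$ meets every $Cq$. By induction, choose $X_i'$ for $i<n$ so that every point of $Y'=\prod_{i<n}X_i'$ shows every pattern in $P_{EC}(Y)$. By compactness, the translations needed for this can be taken from a fixed finite set $V$. Choose $X_n'$ so that all of its points show every pattern in $P_{ECV}(X_n)$.

Let $(y,x)\in Y'\times X_n'$, $\alpha\in P_E(Y)$ and $\beta\in P_E(X_n)$. Some point of $X_n$ carries $\beta$ at each $s\in S$. So after translating $(y,x)$, we may assume that $(s\cdot x)|_E=\beta$ for all $s\in S\cap CV$. Likewise some point of $Y$ carries $\alpha$ at each $c\in C$. So there is $q\in V$ with $(cq\cdot y)|_E=\alpha$ for all $c\in C$. Pick $c\in C$ with $cq\in S$. Then $cq\cdot(y,x)$ restricts to $(\alpha,\beta)$ on $E$.
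\end{proof}

\begin{prop}\label{Prop:Disjoint}
Let $Z$ be a minimal $G$-flow. There is a Vietoris-continuous family $(M_u)$ of subshifts of $2^Q$, indexed by a Cantor space, such that both symbols occur in each $M_u$, and $Z\times\prod_{u\in I}M_u$ is a minimal $G$-flow for every countable set $I$ of indices.
\end{prop}

\begin{proof}
Let $\mathcal{S}$ be the Vietoris closure of the set of strongly irreducible subshifts of $2^Q$ in which both symbols occur. Fix $n$ and a finite $E\subseteq Q$. Consider the tuples in $\mathcal{S}^n$ such that every point of the product shows every $E$-pattern of the product. They form an open set by compactness, and a dense set by Lemma~\ref{Lem:Print} applied to large finite sets containing $E$. So the tuples with minimal product are comeager in $\mathcal{S}^n$. Since $X\times X$ is never minimal for $X\in\mathcal{S}$, the space $\mathcal{S}$ has no isolated points. Mycielski's theorem \cite[19.1]{Ke} now gives a Cantor set $\{M_u\}\subseteq\mathcal{S}$ such that $M_J=\prod_{u\in J}M_u$ is minimal for each finite $J$.

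Call a finite set $J$ \emph{bad} if $Z\times M_J$ is not minimal. For bad $J$, fix a subflow $R_J\subseteq Z\times M_J$ that misses a non-empty open box $U_J\times V_J$, with $U_J$ taken from a countable base of $Z$. Note that $R_J$ projects onto $Z$.

Suppose there are uncountably many pairwise disjoint bad sets. Then infinitely many of them have the same $U_J=U$. Write $Z=\bigcup_{i\le n}g_i^{-1}U$, and take distinct $J_0,\dots,J_n$ among these sets. The flow
\[
\{(z,m_0,\dots,m_n):(z,m_i)\in R_{J_i}\text{ for all }i\le n\}
\]
projects onto the minimal flow $\prod_iM_{J_i}$. So it has a point with $g_i\cdot m_i\in V_{J_i}$ for all $i$. But $g_i\cdot z\in U$ for some $i$, a contradiction.

Hence a maximal family of pairwise disjoint bad sets is countable. Pass to a Cantor set of indices that misses its union. No finite set of the remaining indices is bad, and a product is minimal as soon as its finite subproducts are.
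\end{proof}

\section{The construction}

By Propositions~\ref{Prop:NonAmenable} and~\ref{Prop:Solvable}, Theorem~\ref{Thm:Universal} follows from the next result.

\begin{prop}\label{Prop:Universal}
If $G$ is foldable, then $\cong_G$ is universal.
\end{prop}

\begin{proof}
The orbit relation of the shift action of $H$ on $2^H$ is universal \cite{DJK}, and we reduce it to $\cong_G$. Fix $\pi$, $E$, $B$ and $\phi$ witnessing foldability, and fix a linear order on $B$. Put $A=B^\Sigma\times2\times2$. By Lemma~\ref{Lem:LLL} there is a free subshift $R_0\subseteq\Sp(E)$. Put $R=R_0\times\Net(E)$. By Lemma~\ref{Lem:Binary}, it is enough to produce minimal subshifts of $\Sp(E,A)\times R$. All of these are free.

We first put the folding in a translation invariant form. Let $L=Q\times H$, and put $\lambda_0(v)=(q\pi(v)^{-1},h)$ whenever $\phi(v)=(q,h)$. Every $\lambda$ in the orbit closure of $\lambda_0$ in $(L^+)^G$ has $E^4$-spaced domain, takes the value $(1_Q,1_H)$ on a syndetic set, and satisfies
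\begin{equation}\label{Eq:Pointer}
\lambda(v)=(q,h),\ s\in\Sigma\quad\Longrightarrow\quad\lambda(bv)=(q\pi(b)^{-1},hs)\text{ for some }b\in B.
\end{equation}
Indeed, once a witness to syndeticity is fixed, these conditions are closed and invariant. Fix a minimal flow $Z\subseteq\overline{G\cdot\lambda_0}\times R$. Let $(M_u)$ be given by Proposition~\ref{Prop:Disjoint}, with the index space identified with $2^H$.

Let $G\times H$ act on $2^{Q\times H}$ by $((g,k)\cdot m)(q,h)=m(q\pi(g),hk)$. For $w\in2^H$, put
\[
W_w=\{m\in2^{Q\times H}: m(\cdot,h)\in M_{h\cdot w}\text{ for all }h,\text{ and }m(\cdot,h)=m(\cdot,h')\text{ if }h\cdot w=h'\cdot w\}.
\]
As a $G$-flow, $W_w$ is isomorphic to $\prod_{u\in H\cdot w}M_u$. So $Z\times W_w$ is minimal. Also $s\cdot W_w=W_{s\cdot w}$ for $s\in\Sigma$.

Now we fold. For $z=(\lambda,r)\in Z$ and $m\in2^{Q\times H}$, put $f(z,m)=(x,r)$, where $x\in\Sp(E,A)$ has the same domain as $\lambda$, and
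\[
x(v)=\big((b_s)_{s\in\Sigma},\ \varepsilon,\ m(q\pi(v),h)\big)\quad\text{if }\lambda(v)=(q,h).
\]
Here the \emph{pointer} $b_s$ is the least $b$ satisfying (\ref{Eq:Pointer}), and the \emph{flag} $\varepsilon$ is $1$ exactly when $\lambda(v)=(1_Q,1_H)$. We call the last entry the \emph{data bit}. The map $f$ is $G$-equivariant, and it is continuous at $(z,m)$ whenever $z$ is regular. By Lemma~\ref{Lem:Coding}, the subshift
\[
X_w=\overline{\{f(z,m):z\text{ regular},\ m\in W_w\}}
\]
is minimal.

We check that $w\mapsto X_w$ is Borel. Fix a regular $z$. By minimality, $X_w$ meets a clopen set $O$ exactly when $W_w$ meets $\{m:f(g\cdot z,m)\in O\}$ for some $g\in G$. Each of these countably many sets is clopen and independent of $w$. Whether $W_w$ meets a given clopen set depends only on finitely many equations $h\cdot w=h'\cdot w$, and on finitely many patterns of finitely many $M_{h\cdot w}$. This is a Borel condition on $w$.

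For $s\in\Sigma$, let $\theta_s$ be the block code that replaces the data bit at each $v\in\dom(x)$ by the data bit at $b_sv$, or by $0$ if $b_sv\notin\dom(x)$, and changes nothing else. By (\ref{Eq:Pointer}), we have
\[
\theta_s(f(z,m))=f(z,s\cdot m).
\]
So $\theta_s$ is a conjugacy from $X_w$ to $X_{s\cdot w}$, with inverse $\theta_{s^{-1}}$. Thus points of the same $H$-orbit give conjugate subshifts.

For the converse, suppose $u\notin H\cdot w$. Then $Z\times W_w\times M_u$ is minimal, so $X_w\times M_u$ is minimal by Lemma~\ref{Lem:Coding} applied to $f\times\mathrm{id}$. On the other hand, consider the points $((x,r),m')$ of $X_u\times M_u$ such that at every $v$ with flag $1$, the data bit equals $m'(\pi(v))$. They form a closed invariant set. It contains $(f(z,m),m(\cdot,1_H))$ for regular $z$ and $m\in W_u$. It is a proper subset, because flags equal to $1$ do occur and both symbols occur in $M_u$. So $X_u\times M_u$ is not minimal, and $X_u$ is not conjugate to $X_w$.
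\end{proof}

For the other two theorems, put $Y=\mathrm{SL}_3(\F_2[[t]])$ and $H_0=\mathrm{SL}_3(\F_2[t])$. The group $H_0$ is dense in the compact group $Y$, so its left translation action is free and is ergodic for Haar measure. It has property (T), being a lattice in $\mathrm{SL}_3(\F_2((t^{-1})))$.

\begin{fact}\label{Fact:Treeable}
The orbit relation of a free, ergodic, probability measure preserving action of an infinite countable group with property (T) is not treeable \cite{AdS}. Among countable Borel equivalence relations, treeability passes to Borel subrelations and downward along Borel reductions \cite[Proposition 3.3]{JKL}.
\end{fact}

So it suffices to find an injective Borel map $y\mapsto X_y$, from $Y$ to the subshifts under consideration, such that $X_y$ and $X_{hy}$ are conjugate for all $h\in H_0$. The pullback of conjugacy is then a countable Borel equivalence relation containing the orbit relation of $H_0$.

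\begin{proof}[Proof of Theorem~\ref{Thm:NotTreeable}]
By Proposition~\ref{Prop:Ladder}, there is an $E$-ladder $\psi_0$ with $E$ so large that Lemma~\ref{Lem:Binary} applies to
\[
A=(E^9\cup\{\mathrm{stop}\})\times\mathrm{Mat}_3(\F_2).
\]
Order $E^9$, and let $R=R_0\times\Net(E)$ with $R_0\subseteq\Sp(E)$ free, as before. Every point in the orbit closure of $\psi_0$ in $(\omega^+)^G$ is an $E$-ladder. Fix a regular point $(\psi,r)$ of a minimal subflow of $\overline{G\cdot\psi_0}\times R$.

Write $y\in Y$ as $\sum_iy_it^i$ with $y_i\in\mathrm{Mat}_3(\F_2)$. Define $x_y\in\Sp(E,A)$ on $\dom(\psi)$ by putting $x_y(v)=(b,y_i)$ when $\psi(v)=i$. Here the pointer $b$ is $\mathrm{stop}$ if $i=0$, and is otherwise the least $b\in E^9$ with $\psi(bv)=i-1$. Let $X_y$ be the orbit closure of $(x_y,r)$. It is minimal by Lemma~\ref{Lem:Coding}, and it is free because it maps to $R_0$. Since $x_y$ depends continuously on $y$, the map $y\mapsto X_y$ is Borel.

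Say that $v$ has \emph{height} $i$ in a point of $X_y$ if following pointers from $v$ leads to the pointer $\mathrm{stop}$ after exactly $i$ steps. For each $i$ this is a local condition. In $x_y$, sites of height $i$ exist, and all of them carry the matrix $y_i$. The second property passes to every point of $X_y$. Hence $X_y$ determines $y$.

Let $h=\sum_{j\le d}h_jt^j\in H_0$. Define a block code $\theta_h$ as follows. From a site $v$ of the domain, follow pointers for $d$ steps, or until $\mathrm{stop}$ is reached, reading matrices $a_0,a_1,\dots$ along the way. Replace the matrix $a_0$ at $v$ by $\sum_jh_ja_j$. Since $(hy)_i=\sum_{j\le\min(i,d)}h_jy_{i-j}$, we have $\theta_h(x_y,r)=(x_{hy},r)$. So $\theta_h$ is a conjugacy from $X_y$ to $X_{hy}$, with inverse $\theta_{h^{-1}}$. Lemma~\ref{Lem:Binary} and Fact~\ref{Fact:Treeable} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Toeplitz}]
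Take $\psi$, $T$ and $(N_n)$ from Proposition~\ref{Prop:ToeplitzLadder}, with $E$ as large as in the previous proof. Choose a finite quotient of $G$ whose kernel meets $E^4$ only in $1_G$. In this quotient, take a maximal set that is spaced for the image of $E^2$. Its preimage $\Lambda$ belongs to $\Net(E)$. Now repeat the previous construction with this $\psi$ and with $r=(1_T,1_\Lambda)$.

The point $(x_y,r)$ is Toeplitz, since it is computed from Toeplitz functions by a local rule. The same holds for its image in $2^G$ under Lemma~\ref{Lem:Binary}. In $(x_y,r)$, the sites of height $n$ that are marked by $1_T$ form a coset of $N_n$. This set of sites is computed by a block code and $N_n$ has finite index, so in every point of $X_y$ it is again a coset of $N_n$. The stabilizer of any point is therefore contained in $\bigcap_nN_n=\{1_G\}$. So $X_y$ is a free Toeplitz subshift, and the rest of the argument is unchanged.
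\end{proof}

Our arguments leave two gaps. Lemma~\ref{Lem:Small} fails for virtually cyclic groups, so we learn nothing about $\cong_\Z$. For groups such as $\Z^2$, Theorem~\ref{Thm:NotTreeable} gives a lower bound but not the exact complexity. The following question is a natural next step.

\begin{que}
Suppose $G$ is finitely generated and $\cong_G$ is universal. Must there be an injective Lipschitz map from the infinite binary tree into $G$?
\end{que}

\end{document}
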